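\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\title{Minors and Topological Minors in Graphs with Small Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hadwiger conjectured in 1943 that every graph of chromatic number $k$ has a $K_k$ minor. Counterexamples, all very dense, were announced recently. We prove that for large $k$ the conjecture holds for every graph of clique number at most $\frac13\sqrt{\log k}$. In particular, for each fixed $r$ it holds for all $K_r$-free graphs of large chromatic number. In the other direction, any counterexample can be turned into counterexamples of clique number $\log_2k+O(1)$.

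For fixed $r\ge3$ we show that the largest chromatic number of a $K_r$-free graph with no $K_t$ minor is $(1-2^{2-r}+o(1))t$. This also gives an asymptotic solution to a problem of Dvo\v{r}\'ak and Kawarabayashi on graphs of given treewidth. Both results follow from a bound whose main term depends only on the largest \emph{topological} clique.
\end{abstract}

\maketitle

\section{Introduction}

A recurring question in graph theory is what a graph must contain when it is sparse locally but not globally. Two standard measures of global complexity are the \emph{Haj\'os number} $\sigma(G)$, the largest $m$ such that $G$ contains a subdivision of $K_m$, and the \emph{Hadwiger number} $\eta(G)$, the largest $m$ such that $G$ has a $K_m$ minor. Clearly $\sigma(G)\le\eta(G)$. Both tend to be large under local sparsity. K\"uhn and Osthus \cite{KO1} showed that girth at least $186$ forces $\sigma(G)$ to exceed the minimum degree. Buci\'c, Christoph, M\"uyesser and Steiner \cite{BCMS}, whose paper is our starting point, proved the same for almost all $\ell$-lifts of $K_n$ with $\ell\ge(1+o(1))n$. Here we consider a far weaker local condition, namely the absence of a clique of given order.

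Much of the interest in these parameters comes from colouring. Haj\'os conjectured that $\chi(G)\le\sigma(G)$. Catlin \cite{Cat} refuted this, Erd\H{o}s and Fajtlowicz \cite{EF} showed that $\chi$ can have order $\sigma^2/\log\sigma$, and Liu and Luo \cite{LL} recently proved that this order is the largest possible. The version for minors lasted much longer.

\begin{conjecture}[Hadwiger \cite{Had}]\label{conj}
Every graph of chromatic number $k$ has a $K_k$ minor.
\end{conjecture}

In 2026, OpenAI \cite{OAI1} announced counterexamples with independence number two. Norin and Steiner \cite{NS}, and independently OpenAI \cite{OAI2}, proved that $\chi=O(\eta)$, and the constant has been brought down to $30$ \cite{PW}. It is now natural to ask where the conjecture remains true.

K\"uhn and Osthus \cite{KO2} verified it for $K_{s,s}$-free graphs of large chromatic number. Excluding a clique is harder, because it does not bound the degrees in any useful way. For $K_r$-free graphs, Delcourt and Postle \cite{DP} proved $\chi\le C\eta$ with a large constant $C$. Brada\v{c}, Fox, Steiner, Sudakov and Zhang \cite{BFSSZ} list even the triangle-free case as open, and prove it when the maximum degree is at most $e^{k^{1-\eps}}$. We prove the conjecture with any fixed clique excluded, and we can let the clique grow.

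\begin{theorem}\label{thm:had}
For all sufficiently large $k$, every graph of chromatic number $k$ and clique number at most $\frac13\sqrt{\log k}$ has a $K_k$ minor.
\end{theorem}

Given the counterexamples of \cite{OAI1}, the bound on the clique number cannot be raised beyond a constant times its square.

\begin{theorem}\label{thm:neg}
Let $F$ be any graph with $\chi(F)>\eta(F)$. For every $k\ge\eta(F)+2$ there is a graph of chromatic number $k$ and clique number at most $\log_2k+\omega(F)+1$ which has no $K_k$ minor.
\end{theorem}

When the excluded clique is fixed, we determine the answer up to lower-order terms.

\begin{theorem}\label{thm:sharp}
Fix $r\ge3$. The largest chromatic number of a $K_r$-free graph with no $K_t$ minor is $(1-2^{2-r}+o(1))t$. The same is true of $K_r$-free graphs of treewidth at most $t$.
\end{theorem}

The lower bound is a construction of Dvo\v{r}\'ak and Kawarabayashi \cite{DK}. They solved the treewidth problem for $r=3$ and posed it for $r\ge4$ \cite[Problem 3]{DK}. Our upper bounds come from the following inequality, in which minors enter only through an error term.

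\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $r\ge3$ and $0<\eps\le1$, every $K_r$-free graph with Haj\'os number $\sigma$ and Hadwiger number $\eta$ satisfies
\[
\chi\le\big(1-2^{2-r}+\eps\big)\,\sigma+Cr\eps^{-3}\,\eta^{1-\frac1{2r-3}}\log^{10}(2\eta).
\]
\end{theorem}

Thus for fixed $r$ and large $k$, a $K_r$-free graph of chromatic number $k$ either satisfies Haj\'os' conjecture or has a clique minor of order $k^{1+1/(2r)}$. Some such alternative is needed, because Ramsey graphs violate Haj\'os' conjecture \cite{Tho}. Indeed, there are $K_4$-free graphs on $n$ vertices with $\chi\ge n^{3/5-o(1)}$ \cite{Spe}, and Tur\'an's theorem gives $\sigma=O(\sqrt n)$ for these.

The proof has three parts. In Section~\ref{sec:small} we use expansion to colour graphs whose order is polynomial in $\eta$ with far fewer than $\eta$ colours. In Section~\ref{sec:pieces} we cut an arbitrary graph into pieces which are small or sparse. Each piece sees a few earlier pieces and at most $\sigma$ further vertices. The main new idea is in Section~\ref{sec:colour}, where a family of potentials limits the number of colours that a neighbourhood can meet among those $\sigma$ vertices. The constructions are in Section~\ref{sec:lower}.

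\medskip
\textbf{Notation.} Graphs are finite and simple unless called multigraphs, and logarithms are natural unless a base is shown. We write $\omega$ and $\alpha$ for the clique and independence numbers. For a vertex set $X$, $N(X)$ is the set of vertices outside $X$ with a neighbour in $X$. A set of coloured vertices is \emph{rainbow} if its colours are distinct. A graph is \emph{$s$-choosable} if it can be properly coloured from any lists of size at least $s$.

\section{Preliminaries}\label{sec:prelim}

We use three standard facts.
\begin{enumerate}[(F1)]
\item A graph with no $K_h$ minor has average degree $O(h\sqrt{\log h})$ \cite{Kos,Thm}.
\item A $K_r$-free graph on $m$ vertices has $\alpha\ge\frac12m^{1/(r-1)}$. This follows from $R(r,a+1)\le(a+1)^{r-1}$.
\item A graph on at most $n$ vertices is $(\chi\log n+1)$-choosable. To see this, assign each list colour to a random class of an optimal colouring.
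\end{enumerate}
The next lemma is also classical.

\begin{lemma}\label{lem:subtrees}
Let $T$ be a tree.
\begin{enumerate}[(i)]
\item If a family of subtrees has no $m$ pairwise disjoint members, then some set of fewer than $m$ nodes meets all its members.
\item Given at most $m$ families, each consisting of $m$ pairwise disjoint subtrees, one can pick a member of each family so that the chosen subtrees are pairwise disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
Root $T$ and take a subtree, among all those given, whose top node is deepest. Every given subtree meeting it contains that node. For (i), select the node, discard the subtrees through it and repeat. For (ii), select the subtree, and discard its family and the at most one member of each other family which meets it. Then repeat.
\end{proof}

A graph $F$ is \emph{$W$-near embeddable} if, after deleting at most $W$ \emph{apex} vertices, it is a union $F_0\cup F_1\cup\dots\cup F_\ell$ with $\ell\le W$ and the following properties. The graph $F_0$ is embedded in a surface of Euler genus at most $W$. The \emph{vortices} $F_1,\dots,F_\ell$ are disjoint, and each is assigned its own open disc of the surface, the discs being disjoint from each other and from $F_0$. A vortex meets $F_0$ in vertices $u_1,\dots,u_m$ lying in this order on the boundary of its disc. It has a path decomposition $(B_1,\dots,B_m)$ of width at most $W$ with $u_a\in B_a$.

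We need the structure theorem of Robertson and Seymour \cite{RS} with the polynomial bounds of Gorsky, Seweryn and Wiederrecht.

\begin{theorem}[{\cite[Theorem 1.1]{GSW}}]\label{thm:gsw}
There is an absolute constant $C_0$ such that, for $h\ge5$, every graph $G$ with no $K_h$ minor is obtained by clique-sums from $h^{C_0}$-near embeddable graphs. That is, $G$ has a tree decomposition $(V_x)$ and, for each node $x$, an $h^{C_0}$-near embeddable graph $F_x\supseteq G[V_x]$ on $V_x$, such that $V_x\cap V_y$ is a clique of $F_x$ for each neighbour $y$ of $x$.
\end{theorem}

Only the following feature of near embeddings will be used.

\begin{lemma}\label{lem:near}
Every $W$-near embeddable graph $F$ has a vertex set $S$ such that $F[S]$ is $6$-degenerate and $F-S$ has treewidth $O(W^3)$.
\end{lemma}
\begin{proof}
Let $K$ be the largest subgraph of $F_0$ of minimum degree at least $7$. By Euler's formula it has at most $6W$ vertices. Let $S$ consist of the vertices of $F_0$ which lie neither in $K$ nor in a vortex. Then $F[S]=F_0[S]$ is $6$-degenerate.

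Take the subgraph of $F_0$ induced by the vortex vertices. Inside each disc, add the path $u_1\dots u_m$ and a new vertex adjacent to all the $u_a$. Each component of the resulting graph has radius $O(W)$ and Euler genus at most $W$. So it has treewidth $O(W^2)$ (Eppstein \cite{Epp}; see also \cite{DMW}). In a corresponding tree decomposition, remove the new vertices, replace each $u_a$ by $B_a$, and add $V(K)$ and the apex vertices to all bags. This is a tree decomposition of $F-S$ of width $O(W^3)$.
\end{proof}

\section{Expansion and small graphs}\label{sec:small}

The goal of this section is the following bound.

\begin{theorem}\label{thm:small}
Let $n$ be larger than an absolute constant, and let $5\le h\le n$ and $r\ge3$. Every $K_r$-free graph on at most $n$ vertices with no $K_h$ minor is $\big(h^{1-1/(2r-3)}\log^{10}n\big)$-choosable.
\end{theorem}

We use sublinear expansion in the spirit of Koml\'os and Szemer\'edi \cite{KS}, and build branch sets from hitting sets as in \cite{KN,PRS}. A power saving for the independence ratio of triangle-free graphs was obtained earlier by Dvo\v{r}\'ak and Yepremyan \cite{DY}.

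Put $\lambda=\log n$ and $\delta=1/(10\lambda)$. A graph on $m\le n$ vertices is an \emph{expander} if $|N(X)|\ge\delta|X|$ whenever $|X|\le2m/3$.

\begin{lemma}\label{lem:core}
Let $H$ be an expander on $m$ vertices and let $|U|\le\delta m/100$. Then $H-U$ has an induced subgraph of diameter at most $50\lambda^2$ which misses at most $4|U|/\delta$ vertices of $H$.
\end{lemma}
\begin{proof}
Take a maximal set $X$, disjoint from $U$, with $|X|\le2m/3$ and $|N(X)\setminus U|\le\delta|X|/2$. Expansion gives $|X|\le2|U|/\delta\le m/50$. So $H'=H-(U\cup X\cup N(X))$ misses at most $4|U|/\delta$ vertices. By maximality, every set $Y$ of at most $m/2$ vertices of $H'$ has at least $\delta|Y|/2$ neighbours in $H'$. Hence every ball of radius $25\lambda^2$ in $H'$ has more than $m/2$ vertices, and any two such balls meet.
\end{proof}

We call this subgraph the \emph{core} of $H-U$. Any $a$ of its vertices lie in a connected subgraph of the core with at most $50\lambda^2a$ vertices.

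\begin{lemma}\label{lem:minor}
Let $d$ be an integer with $\lambda^4\le d\le2h\lambda^4$, and let $H$ be an expander on $m\ge h^2\lambda^{11}/d$ vertices. If every induced subgraph on at least $m/2$ vertices has maximum degree at least $d$, then $H$ has a $K_h$ minor.
\end{lemma}
\begin{proof}
Set
\[
q=\lceil h\lambda\rceil,\qquad a=\big\lceil\sqrt{m/d}\,\big\rceil,\qquad\theta=\lceil200qad/(\delta m)\rceil.
\]
The hypotheses give $a(d+1)\le m/4$ and $qa\le4m\lambda^{-9/2}$. We choose $2q$ disjoint connected sets one at a time, each of size at most $50\lambda^2a$. Their total size is at most $u=100\lambda^2qa\le\delta m/200$.

Each of the first $q$ sets $T_i$ comes with a set $L_i$ of $ad$ vertices, all having a neighbour in $T_i$. Call a vertex \emph{full} if it lies in $\theta$ of the sets $L_i$ chosen so far. At most $qad/\theta\le\delta m/200$ vertices are full. To choose $T_i$, let $U$ consist of the full vertices and the earlier sets $T_j$. The core of $H-U$ has at least $3m/4$ vertices, so we can greedily find in it $a$ disjoint stars with $d$ leaves each. Let $L_i$ be the set of leaves, and let $T_i$ be a connected subset of the core containing the centres. No vertex ends up in more than $\theta$ of the sets $L_i$.

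To choose each of the last $q$ sets, let $U$ be the union of all earlier connected sets, and let $H'$ be the core of $H-U$. Then
\[
\sum_i|L_i\setminus V(H')|\le\frac{4u\theta}{\delta}\le4000\lambda^3qa\big(1+8000d\lambda^{-7/2}\big)\le\frac{qad}4.
\]
So at least $q/2$ of the sets $L_i$ have at least $ad/2$ vertices in $H'$. A random sample of $a$ vertices of $H'$ meets each of these with probability at least $1-e^{-a^2d/(2m)}>1/3$. Fix a sample meeting at least $q/6$ of them, and connect it inside $H'$.

Contracting the $2q$ sets gives a minor of average degree at least $q/6\ge h\lambda/6$. By (F1) it has a $K_h$ minor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Put $\mu=h^{1-1/(2r-3)}$ and $d=\lceil\mu\lambda^4\rceil$. Let $G'$ be an induced subgraph of the given graph, with $n'$ vertices. As long as some component is not an expander, choose a set $X$ witnessing this and delete $N(X)$. Each vertex lies in such a set $X$ at most $\log_{3/2}n$ times, so at most $\delta n'\log_{3/2}n\le n'/4$ vertices are deleted.

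Consider a remaining component, with $m$ vertices. If $m<h^2\lambda^{11}/d\le h^{(2r-2)/(2r-3)}\lambda^7$, then (F2) gives an independent set of size at least $m/(2\mu\lambda^7)$. Otherwise, by Lemma~\ref{lem:minor}, some $m/2$ or more of its vertices induce a graph of maximum degree less than $d$. This gives an independent set of size at least $m/(2d)$.

Hence $\alpha(G')\ge n'/(3\mu\lambda^7)$. Removing independent sets greedily shows that $\chi\le4\mu\lambda^8$, and (F3) completes the proof.
\end{proof}

\section{Cutting a graph into pieces}\label{sec:pieces}

We now describe the order in which the vertices will be coloured. The decomposition is related to the quasi-tree-partitions of Liu and Wood \cite{LW}, which were used for proper colourings in \cite{LL}. There, each vertex has its own small set of exceptional neighbours. We need one exceptional set for a whole piece, and we need to follow how this set changes.

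\begin{lemma}\label{lem:pieces}
There is an absolute constant $C_1\ge1$ with the following property. Let $h\ge5$ and let $G$ have no $K_h$ minor. Then there is a $6$-degenerate graph $H$ with $V(H)\subseteq V(G)$, and a partition of $V(G)$ into possibly empty \emph{pieces}. The pieces are the nodes of a rooted forest, and every edge of $G$ lies inside a piece or joins a piece to an ancestor. Each piece $X$ is declared \emph{small}, in which case $|X|\le h^{C_1}$, or \emph{sparse}, in which case $G[X]\subseteq H$.

Moreover, each piece $X$ has a set $A_X$ of at most $\sigma(G)$ vertices in its ancestors, and a set $\cP_X$ of at most $7$ ancestors, such that:
\begin{enumerate}[\bf P1]
\item Every neighbour of $X$ in an ancestor lies in $A_X$ or in a member of $\cP_X$.
\item If $X'$ is a child of $X$, then $\cP_{X'}\subseteq\cP_X\cup\{X\}$. Every vertex of $A_{X'}\setminus A_X$ lies in a member of $(\cP_X\cup\{X\})\setminus\cP_{X'}$.
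\item For every sparse piece $P$, the set $A_X\cap P$ is a clique of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Root the decomposition of Theorem~\ref{thm:gsw}. Let $\partial_x$ be the intersection of $V_x$ with the parent bag (empty at the root). Apply Lemma~\ref{lem:near} to $F_x$, and remove $\partial_x$ from the resulting set to obtain $S_x$. The lemma also bounds the clique number of $F_x$, so $|\partial_x|\le h^{O(1)}$. A vertex of $S_x$ has $x$ as the top node whose bag contains it, so the sets $S_x$ are disjoint. Let $H$ be the disjoint union of the graphs $F_x[S_x]$.

Take a tree decomposition of $F_x-(S_x\cup\partial_x)$ of width $h^{O(1)}$, on a tree $T^x$, and add $S_x\cup\partial_x$ to all its bags. For each child $y$ of $x$, some bag contains the clique $\partial_y$. Join the corresponding node to a node of $T^y$. This gives a tree decomposition $(T,\beta)$ of $G$. For $a\in T^x$ we can write
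\[
\beta(a)=S_x\sqcup\beta'(a),\qquad\partial_x\subseteq\beta'(a),\qquad|\beta'(a)|\le w=h^{O(1)}.
\]

\emph{The recursion.} Round $i$ starts with a connected set $Y_i$ and a subtree $T_i$ of $T$ which contains every node whose bag meets $Y_i$. The set $\partial T_i$ of neighbours of $T_i$ in $T$ will have size at most two. Initially $Y_1$ is any component of $G$ and $T_1=T$. We choose a set $D_i$ of nodes of $T_i$, as specified below, and put
\[
X_i=Y_i\cap\bigcup_{a\in D_i}\beta(a),\qquad X_i'=Y_i\cap\bigcup_{a\in D_i}\beta'(a),\qquad X_i''=X_i\setminus X_i'.
\]
The recursion continues separately in each component $Y_{i+1}$ of $G[Y_i\setminus X_i]$. Here $T_{i+1}$ is the component of $T_i-D_i$ containing the nodes whose bags meet $Y_{i+1}$.

From now on we follow a single branch. The nodes of $\partial T_i$ lie in $D_1\cup\dots\cup D_{i-1}$. Every vertex of $N(Y_i)$ lies both in a bag of $T_i$ and in a bag outside $T_i$, hence in a bag of $\partial T_i$.

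The \emph{origin} of $x$ is the first round $j$ in which $D_j$ meets $T^x$. Note that then $S_x\cap Y_j\subseteq X_j$. Let $O_i$ be the set of origins of those $x$ for which $T^x$ meets $\partial T_i$, so that $|O_i|\le2$. Since $T^x$ is connected,
\begin{equation}\label{eq:origin}
\text{if $x$ has origin $j<i$ and $T^x$ meets $T_i$, then $j\in O_i$.}
\end{equation}
As $\partial T_{i+1}\subseteq\partial T_i\cup D_i$, it follows that $O_{i+1}\subseteq O_i\cup\{i\}$. Define
\[
Z_i=N(Y_i)\setminus\bigcup_{j\in O_i}X_j.
\]

\begin{claim*}
We have $|Z_i|\le6w$, and $Z_i\cap X_j''$ is a clique of $H$ for every $j<i$.
\end{claim*}
\begin{proof}
Let $u\in Z_i$, and choose $a\in\partial T_i$ with $u\in\beta(a)$, say $a\in T^x$. Either $u\in\beta'(a)$ or $u\in S_x$. In the second case let $j\in O_i$ be the origin of $x$. As $u\notin X_j$, we have $u\notin Y_j$, and so $u\in N(Y_j)$. Thus $u\in\beta(b)$ for some $b\in\partial T_j$. By the definition of origin $b\notin T^x$, so $u\in\beta'(b)$. Hence $Z_i$ is covered by six sets of the form $\beta'(\cdot)$.

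Now let $u,v\in Z_i\cap X_j''$ be distinct, so that $j\notin O_i$. Then $u\in S_x$ and $v\in S_y$ for some $x,y$ with origin $j$. By \eqref{eq:origin}, $T_i$ avoids $T^x$ and $T^y$. As $u$ and $v$ lie in bags of $T_i$, this subtree lies below both $T^x$ and $T^y$. If $x\ne y$, we may therefore assume that $y$ is a descendant of $x$. But then $u\in\partial_y$, and so $u\in X_j'$, a contradiction. Hence $x=y$, and $u,v\in\partial_z$, where $z$ is the child of $x$ in the direction of $T_i$. Thus $uv\in E(H)$.
\end{proof}

\emph{The choice of $D_i$.} For distinct $z,z'\in Z_i$, consider the connected subsets of $Y_i$ which contain a neighbour of $z$ and a neighbour of $z'$. The nodes whose bags meet such a set form a subtree of $T_i$. Call $z,z'$ \emph{linked} if $h^2$ of these subtrees are pairwise disjoint. For every pair which is not linked, use Lemma~\ref{lem:subtrees}(i) to put into $D_i$ fewer than $h^2$ nodes meeting all its subtrees. Add one node whose bag meets $Y_i$, so that the recursion terminates.

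Finally, take the smallest subtree of $T$ containing $\partial T_i$ and the nodes chosen so far, and add to $D_i$ all its nodes of degree at least three. These lie in $T_i$. Every component of $T_i-D_i$ now has at most two neighbours in $T$, and $|D_i|\le2(36w^2h^2+3)$. In particular $|X_i'|\le h^{C_1}$ for a suitable $C_1$.

Put $A_1=\emptyset$ and $A_{i+1}=N(Y_{i+1})\cap Z_i$. The set $Y_{i+1}$ is connected and avoids the bags of $D_i$, so any two vertices of $A_{i+1}$ are linked. Suppose $A_{i+1}$ had $\sigma(G)+1\le h$ vertices. By Lemma~\ref{lem:subtrees}(ii), all pairs of these could be joined by paths with disjoint interiors in $Y_i$, which is impossible. So $|A_{i+1}|\le\sigma(G)$.

\emph{The forest.} Declare $X_i'$ small and $X_i''$ sparse. To see that $G[X_i'']\subseteq H$, note that an edge between $S_x$ and $S_y$ with $x\ne y$ has an end in $\partial_x\cup\partial_y$. If both $T^x$ and $T^y$ meet $D_i$, that end is not in $X_i''$.

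Make $X_i''$ the child of $X_i'$, and make the pieces $X_{i+1}'$ the children of $X_i''$. Assign the set $A_i$ to both pieces of round $i$. Let $\cP_{X_1'}=\emptyset$, and let $\cP_{X_{i+1}'}$ consist of the at most six pieces of the rounds in $O_i\cup\{i\}$. Let $\cP_{X_i''}=\cP_{X_i'}\cup\{X_i'\}$.

Property \textbf{P1} follows from $N(Y_{i+1})\subseteq A_{i+1}\cup\bigcup_{j\in O_i\cup\{i\}}X_j$. Property \textbf{P2} follows from this inclusion, the definition of $Z_{i+1}$, and $O_{i+1}\subseteq O_i\cup\{i\}$. Property \textbf{P3} follows from the claim.
\end{proof}

\section{Colouring the pieces}\label{sec:colour}

If every piece could be coloured with few colours from any large lists, Lemma~\ref{lem:pieces} would give a bound slightly above $\sigma$. To get below $\sigma$, we must ensure that no neighbourhood sees too many colours on $A_X$. This resembles the online colouring game of Dvo\v{r}\'ak and Kawarabayashi \cite{DK}, except that a whole piece arrives at once.

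Put $p=r-2$. A neighbourhood contains no $K_{p+1}$, so it would be enough to bound the number of colours on $K_{p+1}$-free subsets of $A_X$. To maintain such a bound, we control the $K_{j+1}$-free subsets for all $j\le p$ simultaneously. A new vertex will either reuse a colour, which protects the bounds for large $j$, or extend a clique, which protects the bounds for small $j$. Usually it must do both.

Throughout this section $G$ is $K_r$-free, and some of its vertices are properly coloured from a set of $k$ colours.

\begin{definition*}
A \emph{cell} is a nonempty set of coloured vertices in which any two vertices of different colours are adjacent. For a partition $\cQ$ of a set into cells, $\Psi_j(\cQ)$ is the largest size of a rainbow subset with at most $j$ vertices in each cell. A vector $(b_1,\dots,b_p)$ \emph{bounds} a set if the set has a partition $\cQ$ into cells with $\Psi_j(\cQ)\le b_j$ for all $1\le j\le p$.
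\end{definition*}

A vector bounding a set also bounds its subsets. If $b$ bounds $A$ and $b'$ bounds $A'$, then $b+b'$ bounds $A\cup A'$.

Given a partition $\cQ$ of a set $A_0$ into cells, form a bipartite multigraph whose nodes are the cells and all $k$ colours. Each vertex of $A_0$ is an edge joining its cell to its colour. Then $\Psi_j$ is additive over the components of this multigraph. Consider a component $\Gamma$ with $q$ cells, $c$ colours and $e$ edges.
\begin{itemize}
\item For $1\le j\le p$, $\Gamma$ is a \emph{gadget of level $j$} if it is a tree and $\Psi_j(\Gamma)=c=jq$.
\item $\Gamma$ is a \emph{gadget of level $p+1$} if $\Psi_p(\Gamma)<c$. An unused colour is an example.
\end{itemize}
A component has at most one level. The first inequality in the next lemma is the source of the constant $1-2^{2-r}$.

\begin{lemma}\label{lem:gadgets}
\begin{enumerate}[(i)]
\item For $1\le j\le p$ there are at least $2\Psi_j(\cQ)-\Psi_{j-1}(\cQ)-|A_0|$ gadgets of level $j$. There are at least $k-\Psi_p(\cQ)$ gadgets of level $p+1$.
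\item A gadget $\Gamma$ of level $i\le p$ with $q$ cells has $\Psi_j(\Gamma)=\min(i,j)\,q$.
\item Let $v\notin A_0$ and let $\Gamma$ be a gadget. Then some colour of $\Gamma$ appears on no neighbour of $v$ in $A_0$, or else $\Gamma$ has level at most $p$ and $v$ is adjacent to all vertices of one of its cells.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) In a component $\Gamma$, take a set attaining $\Psi_j$ and remove one vertex from every cell in which it has $j$ vertices. This shows that $\Psi_j-\Psi_{j-1}\le q$, with equality only if $\Psi_j=jq$. Also $\Psi_j\le c$, and $e\ge q+c-1$ by connectivity. Therefore
\[
2\Psi_j(\Gamma)-\Psi_{j-1}(\Gamma)-e\le q+c-e\le1.
\]
The left side equals $1$ only for a gadget of level $j$. Summing over the components proves the first statement.

For the second, root a spanning tree of $\Gamma$ at a colour. A cell has at most $p+1$ colours because $G$ is $K_{p+2}$-free, so it has at most $p$ children. The edges joining the non-root colours to their parents show that $\Psi_p(\Gamma)\ge c-1$. Again we sum over the components.

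(ii) The gadget has exactly $iq$ colours, and it has a rainbow set with exactly $i$ vertices in each cell.

(iii) Suppose the level is at most $p$ and $v$ has a non-neighbour in every cell. Then $v$ has at most $e-q=c-1$ neighbours in $\Gamma$, so it misses a colour. Suppose the level is $p+1$. A rainbow set of neighbours of $v$ has at most $p$ vertices in each cell, since these form a clique together with $v$. So $v$ sees at most $\Psi_p(\Gamma)<c$ colours of $\Gamma$.
\end{proof}

We now fix the parameters. Let $h=\max\{\eta(G)+1,h_0\}$ for a large absolute constant $h_0$, and apply Lemma~\ref{lem:pieces}. Let
\[
s=\big\lceil h^{1-1/(2r-3)}(C_1\log h)^{10}\big\rceil.
\]
By Theorem~\ref{thm:small}, every small piece is $s$-choosable. It also has at most $e^s$ vertices. Put
\[
\gamma=\eps/3,\qquad t=\max\{\sigma(G),\,10^8r\gamma^{-3}s\},\qquad\tau=\gamma t/100,
\]
\[
m_j=(1-2^{-j}+\gamma)t\quad(0\le j\le p),\qquad k=\lceil m_p+\gamma t\rceil\le2t.
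\]
Write $\mathbf m=(m_1,\dots,m_p)$, and note that
\begin{equation}\label{eq:m}
2m_j-m_{j-1}-t=\gamma t.
\end{equation}

A subset of a piece is \emph{admissible} if the piece is small, or if the piece is sparse and the subset is a clique of $H$. We do not know in advance which admissible subset of a piece will enter a later set $A_X$. So each piece keeps a private reserve of older vertices, into whose cells any admissible subset can be inserted.

\begin{definition*}
Let $A$ be a set of coloured vertices and $\cP$ a set of coloured pieces. The pair $(A,\cP)$ is \emph{sound} if there is a set $A_0\subseteq A$ and, for each $P\in\cP$, a set $R_P$ of coloured vertices and a vector $b^P$, such that:
\begin{enumerate}[\bf S1]
\item $A\subseteq A_0\cup\bigcup_{P\in\cP}R_P$.
\item At most $\tau$ colours appear on $P\cup R_P$, and all entries of $b^P$ are at most $\tau$.
\item $b^P$ bounds $R_P\cup K$ for every admissible $K\subseteq P$.
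\item $\mathbf m-\sum_{P\in\cP}b^P$ bounds $A_0$.
\end{enumerate}
\end{definition*}

\begin{lemma}\label{lem:extend}
Let $(A,\cP)$ be sound, with $|A|\le t$ and $|\cP|\le7$. Let $X$ be an uncoloured piece whose coloured neighbours all lie in $A$ or in members of $\cP$. Then the colouring extends properly to $X$ in such a way that $(A,\cP\cup\{X\})$ is sound.
\end{lemma}
\begin{proof}
Let $\cQ$ be a partition of $A_0$ witnessing \textbf{S4}. Call $j\in\{1,\dots,p\}$ \emph{tight} if $\Psi_j(\cQ)>m_j-8\tau$. Let $J$ consist of the tight indices together with $p+1$. By Lemma~\ref{lem:gadgets}(i) and \eqref{eq:m}, there are at least $\gamma t-16\tau$ gadgets of each level in $J$.

Put $L=\lceil8/\gamma\rceil$. At most $\gamma t/4$ gadgets have more than $L$ colours. At most $7\tau$ gadgets have a colour appearing on some $P\cup R_P$ with $P\in\cP$. After discarding both kinds, at least $\gamma t/2$ gadgets of each level in $J$ remain. Keep
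\[
f=\lfloor\tau/(rL)\rfloor
\]
of each level, and from now on consider only these. Together they have at most $\tau$ colours.

Let $v\in X$. A gadget \emph{offers $v$ a colour} if one of its colours appears on no neighbour of $v$ in $A_0$. By \textbf{S1} and our choice of gadgets, such a colour appears on no coloured neighbour of $v$ at all. A gadget \emph{offers $v$ a cell} if $v$ is adjacent to all vertices of one of its cells.

Let $\ell(v)$ be the least level in $J$ at which at least $f/2$ gadgets offer $v$ a colour. This exists by Lemma~\ref{lem:gadgets}(iii). Let $\ell^-(v)$ be the preceding element of $J$, if there is one. By the same lemma, at least $f/2$ gadgets of level $\ell^-(v)$ offer $v$ a cell.

\begin{claim*}
We can give each $v\in X$ a \emph{donor}, which is a gadget of level $\ell(v)$, and a colour offered by that donor. If $\ell^-(v)$ exists, we can also give $v$ a \emph{receiver}, which is a gadget of level $\ell^-(v)$ offering it a cell. This can be done so that the colouring is proper and, within any admissible set, no gadget is both a donor and a receiver, and vertices with the same receiver have the same colour.
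\end{claim*}
\begin{proof}
Suppose $X$ is sparse. Go through $X$ in an order in which each vertex has at most six earlier neighbours in $H$. As $f/2>12$, each vertex can avoid all gadgets used by these neighbours. This proves the claim in the sparse case.

Suppose $X$ is small, and put $g=\lfloor f/(8L)\rfloor$. The choice of $t$ gives $g\ge1000s$. Independently for each level $\ell\in J$, choose uniformly at random distinct gadgets $\Delta_i^\ell$ and $\Lambda_{i,a}^\ell$ of that level, for $1\le i\le g$ and $1\le a\le L$. Number the colours of every gadget in advance.

Put the $a$th colour of $\Delta_i^{\ell(v)}$ on the list of $v$ if it is offered to $v$ and, in case $\ell^-(v)$ exists, $\Lambda_{i,a}^{\ell^-(v)}$ offers $v$ a cell. If $v$ takes this colour, these two gadgets will be its donor and receiver. Each $\Lambda^\ell_{i,a}$ is then associated with at most one colour, so any proper colouring from these lists is as required.

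Fix $v$. For $i=1,\dots,g$ in turn, reveal $\Delta_i^{\ell(v)}$. If it offers $v$ a colour, take the first such colour and reveal the corresponding receiver, if one is needed. Conditional on the past, each of the two succeeds with probability at least $(f/2-g)/f\ge1/4$. So the size of the list of $v$ dominates a binomial variable with parameters $g$ and $1/16$. By Chernoff's inequality it is less than $g/32$ with probability at most $e^{-g/128}<1/|X|$. Hence in some outcome all lists have size at least $g/32\ge s$, and $G[X]$ can be coloured from them.
\end{proof}

Let $R_X$ be the set of vertices of $A_0$ in the kept gadgets of level at most $p$. Replace $A_0$ by $A_0\setminus R_X$, and define
\[
b_j^X=\begin{cases}\Psi_j(\cQ|_{R_X})&\text{if $j$ is tight,}\\ \tau&\text{otherwise.}\end{cases}
\]
Conditions \textbf{S1} and \textbf{S2} hold. Condition \textbf{S4} holds for tight $j$ because $\Psi_j$ is additive over components. It holds for the other $j$ because $\Psi_j(\cQ)\le m_j-8\tau$ and there are at most eight pieces.

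It remains to check \textbf{S3}. Let $K\subseteq X$ be admissible. Starting from $\cQ|_{R_X}$, insert each $v\in K$ into a cell offered by its receiver, or into a new singleton cell if it has no receiver. Vertices inserted into the same cell have the same colour, so this is a partition of $R_X\cup K$ into cells. If $j$ is not tight, the bound $\tau$ is immediate from \textbf{S2}.

Let $j$ be tight. Call a gadget of $R_X$ \emph{high} if its level exceeds $j$, or if its level is $j$ and it is the receiver of a vertex of $K$. Call it \emph{low} otherwise. Consider $v\in K$.
\begin{itemize}
\item If $\ell(v)\le j$, then the donor of $v$ is low. So $v$ has a colour of a low gadget.
\item If $\ell(v)>j$, then $\ell^-(v)\ge j$ because $j\in J$. So $v$ lies in a cell of a high gadget.
\end{itemize}
Thus every vertex of $R_X\cup K$ has a colour of a low gadget or lies in a cell of a high gadget. A rainbow set with at most $j$ vertices per cell therefore has size at most
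\[
\sum_{\Gamma\text{ low}}\#\{\text{colours of }\Gamma\}+\sum_{\Gamma\text{ high}}j\cdot\#\{\text{cells of }\Gamma\}.
\]
By Lemma~\ref{lem:gadgets}(ii), this equals $\Psi_j(\cQ|_{R_X})=b_j^X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We colour the pieces from the roots downwards, keeping $(A_X,\cP_X)$ sound when we reach $X$. At a root both sets are empty, so this holds. By \textbf{P1} and Lemma~\ref{lem:extend}, we can colour $X$ so that $(A_X,\cP)$ is sound, where $\cP=\cP_X\cup\{X\}$. Fix witnesses $A_0,R_P,b^P$.

Let $X'$ be a child of $X$. Keep $R_P$ and $b^P$ for $P\in\cP_{X'}$, and set
\[
A_0'=A_{X'}\cap\Big(A_0\cup\bigcup_{P\in\cP\setminus\cP_{X'}}(R_P\cup P)\Big).
\]
Then \textbf{S1} holds by \textbf{P2}. Each set $A_{X'}\cap P$ is admissible by \textbf{P3}. So \textbf{S3} and \textbf{S4} show that $A_0'$ is bounded by
\[
\Big(\mathbf m-\sum_{P\in\cP}b^P\Big)+\sum_{P\in\cP\setminus\cP_{X'}}b^P=\mathbf m-\sum_{P\in\cP_{X'}}b^P.
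\]
Hence $(A_{X'},\cP_{X'})$ is sound. Different branches of the forest have no edges between them, so the whole graph is properly coloured. We conclude that
\[
\chi(G)\le k\le(1-2^{2-r}+\eps)t\le(1-2^{2-r}+\eps)\sigma(G)+2\cdot10^8r\gamma^{-3}s.
\]
Since $h=O(\eta(G))$, this is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:had}]
Let $r=\lfloor\frac13\sqrt{\log k}\rfloor+1$. Suppose $G$ is $K_r$-free, has chromatic number $k$, and has $\sigma(G)\le\eta(G)<k$. Theorem~\ref{thm:main} with $\eps=2^{1-r}$ gives
\[
k\le(1-2^{1-r})k+Cr8^rk^{1-1/(2r-3)}\log^{10}(2k),
\]
and so $k^{1/(2r-3)}\le Cr16^r\log^{10}(2k)$. The left side is at least $\exp(\frac32\sqrt{\log k})$. The right side is at most $\exp(\sqrt{\log k})$ for large $k$, a contradiction.
\end{proof}

\section{Graphs with small cliques and no large clique minor}\label{sec:lower}

Both lower bounds use the following construction, which is essentially that of Dvo\v{r}\'ak and Kawarabayashi \cite{DK}. We include a proof because we need the distinguished sets.

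\begin{lemma}\label{lem:game}
For all positive integers $w,j,k$ there is a $K_{j+2}$-free graph, with a tree decomposition whose bags have size at most $w$, and a family $\mathcal B$ of subsets of bags such that the following holds. Each member of $\mathcal B$ is $K_{j+1}$-free and has size $w-\lfloor w/2^j\rfloor$, and in every proper $k$-colouring some member of $\mathcal B$ is rainbow.
\end{lemma}
\begin{proof}
Consider a game in which Builder holds at most $w$ vertices at a time. He may discard vertices, or add a vertex joined to some of those he holds. Painter must colour each new vertex properly, with one of $k$ colours, as soon as it appears.

Suppose Builder holds a rainbow independent set $I$ of size $a-1$. He adds $b_1,b_2,\dots$, joining $b_i$ to those vertices of $I$ which have the colours of $b_1,\dots,b_{i-1}$. He stops as soon as some $b_i$ gets a colour not on $I$, which happens for some $i\le a$. Then $b_1,\dots,b_i$ and the vertices of $I$ with the remaining colours form a rainbow independent set of size $a$. This uses at most $2a-1$ places.

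Starting from the empty set, Builder thus forces a rainbow independent set of size $\lceil w/2\rceil$. He keeps it and repeats the strategy in the remaining $\lfloor w/2\rfloor$ places, joining every new vertex to all kept vertices. After $j$ stages he holds a rainbow set of size $w-\lfloor w/2^j\rfloor$ which is a union of $j$ independent sets. The earlier neighbours of each new vertex also form a union of at most $j$ independent sets.

Now take the whole game tree of this strategy, branching over Painter's replies. Create one vertex for each move in which Builder adds a vertex. The sets he holds are the bags of a tree decomposition of the resulting graph, which is $K_{j+2}$-free. Let $\mathcal B$ consist of his final sets. Any proper $k$-colouring determines a play of the game, and the final set of this play is rainbow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The upper bounds follow from Theorem~\ref{thm:main}, since $\sigma\le\eta$ and a graph of treewidth at most $t$ has no $K_{t+2}$ minor. For the lower bounds, apply Lemma~\ref{lem:game} with $j=r-2$ and $w=k=t-1$. The graph obtained is $K_r$-free and has treewidth at most $t-2$, so it has no $K_t$ minor. Its chromatic number is at least $(1-2^{2-r})(t-1)$.
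\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Apply Lemma~\ref{lem:game} with $w=k-1-\eta(F)$ and $j=\lfloor\log_2w\rfloor+1$, so that the members of $\mathcal B$ have size $w$. For each $B\in\mathcal B$, add a new copy of $F$ and join it completely to $B$.

The resulting graph has clique number at most $j+\omega(F)$. It is obtained by clique-sums from graphs on at most $w$ vertices and copies of the join of $K_w$ with $F$. Hence its Hadwiger number is at most $w+\eta(F)=k-1$. In any proper $k$-colouring some $B$ is rainbow, so at least $w+\chi(F)\ge k$ colours are used. Thus the chromatic number is at least $k$, and a suitable induced subgraph has chromatic number exactly $k$.
\end{proof}

\section{Concluding remarks and open problems}

Let $\omega^*(k)$ be the smallest clique number of a graph of chromatic number $k$ with no $K_k$ minor. Theorems~\ref{thm:had} and~\ref{thm:neg}, together with \cite{OAI1}, show that
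\[
\tfrac13\sqrt{\log k}<\omega^*(k)\le\log_2k+O(1)
\]
for large $k$. We have not closed this gap. Our proof stops where the saving $2^{2-r}t$ becomes comparable to the number of colours, about $t^{1-1/(2r-3)}$, that we spend on one small piece. A piece which is almost completely joined to a large set $A_X$ should exclude a much smaller minor than $K_t$. Exploiting this may lead to $\omega^*(k)=\Theta(\log k)$.

Theorem~\ref{thm:sharp} leaves the lower-order term open. Is the answer $(1-2^{2-r})t+O_r(1)$? Nothing in this paper concerns small values of $k$, and the threshold in Theorem~\ref{thm:had} depends on the constants in Theorem~\ref{thm:gsw}.

Finally, Theorem~\ref{thm:main} shows that a $K_r$-free graph of large chromatic number $k$ which violates Haj\'os' conjecture has a clique minor of order $k^{1+c}$ for some $c=c(r)>0$. It would be interesting to determine the best exponent for each $r\ge4$.

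\begin{thebibliography}{99}

\bibitem{BFSSZ} D.~Brada\v{c}, J.~Fox, R.~Steiner, B.~Sudakov, and S.~Zhang. Coloring small locally sparse degenerate graphs and related problems. arXiv:2601.15245, 2026.

\bibitem{BCMS} M.~Buci\'c, M.~Christoph, A.~M\"uyesser, and R.~Steiner. Topological minors in typical lifts. arXiv preprint, 2024.

\bibitem{Cat} P.~A. Catlin. Haj\'os' graph-coloring conjecture: variations and counterexamples. \emph{J. Combin. Theory Ser. B}, 26:268--274, 1979.

\bibitem{DP} M.~Delcourt and L.~Postle. Reducing linear Hadwiger's conjecture to coloring small graphs. \emph{J. Amer. Math. Soc.}, 38:481--507, 2025.

\bibitem{DMW} V.~Dujmovi\'c, P.~Morin, and D.~R. Wood. Layered separators in minor-closed graph classes with applications. \emph{J. Combin. Theory Ser. B}, 127:111--147, 2017.

\bibitem{DK} Z.~Dvo\v{r}\'ak and K.~Kawarabayashi. Triangle-free graphs of tree-width $t$ are $\lceil(t+3)/2\rceil$-colorable. \emph{European J. Combin.}, 66:95--100, 2017.

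\bibitem{DY} Z.~Dvo\v{r}\'ak and L.~Yepremyan. Independence number in triangle-free graphs avoiding a minor. arXiv:1907.12999, 2019.

\bibitem{Epp} D.~Eppstein. Diameter and treewidth in minor-closed graph families. \emph{Algorithmica}, 27:275--291, 2000.

\bibitem{EF} P.~Erd\H{o}s and S.~Fajtlowicz. On the conjecture of Haj\'os. \emph{Combinatorica}, 1:141--143, 1981.

\bibitem{GSW} M.~Gorsky, M.~T. Seweryn, and S.~Wiederrecht. Polynomial bounds for the Graph Minor Structure Theorem. arXiv:2504.02532, 2025.

\bibitem{Had} H.~Hadwiger. \"Uber eine Klassifikation der Streckenkomplexe. \emph{Vierteljschr. Naturforsch. Ges. Z\"urich}, 88:133--142, 1943.

\bibitem{KS} J.~Koml\'os and E.~Szemer\'edi. Topological cliques in graphs II. \emph{Combin. Probab. Comput.}, 5:79--90, 1996.

\bibitem{Kos} A.~V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. \emph{Combinatorica}, 4:307--316, 1984.

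\bibitem{KN} M.~Krivelevich and R.~Nenadov. Complete minors in graphs without sparse cuts. \emph{Int. Math. Res. Not.}, 2021.

\bibitem{KO1} D.~K\"uhn and D.~Osthus. Topological minors in graphs of large girth. \emph{J. Combin. Theory Ser. B}, 86:364--380, 2002.

\bibitem{KO2} D.~K\"uhn and D.~Osthus. Complete minors in $K_{s,s}$-free graphs. \emph{Combinatorica}, 25:49--64, 2005.

\bibitem{LL} C.-H. Liu and J.~Luo. Chromatic number of graphs excluding a subdivision of a complete graph. arXiv:2612.15250, 2026.

\bibitem{LW} C.-H. Liu and D.~R. Wood. Quasi-tree-partitions of graphs. arXiv preprint, 2024.

\bibitem{NS} S.~Norin and R.~Steiner. A proof of the linear Hadwiger conjecture. arXiv:2610.05291, 2026.

\bibitem{OAI1} OpenAI. A counterexample to Hadwiger's conjecture. Preprint, github.com/openai/math, 2026.

\bibitem{OAI2} OpenAI. A linear list-coloring bound in terms of the Hadwiger number. Preprint, github.com/openai/math, 2026.

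\bibitem{PRS} S.~Plotkin, S.~Rao, and W.~D. Smith. Shallow excluded minors and improved graph decompositions. In \emph{Proc. 5th ACM--SIAM Symposium on Discrete Algorithms}, pages 462--470, 1994.

\bibitem{PW} L.~Postle and D.~R. Wood. Every $K_{t+1}$-minor-free graph is $30t$-colourable. arXiv:2612.07294, 2026.

\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors XVI. Excluding a non-planar graph. \emph{J. Combin. Theory Ser. B}, 89:43--76, 2003.

\bibitem{Spe} J.~Spencer. Asymptotic lower bounds for Ramsey functions. \emph{Discrete Math.}, 20:69--76, 1977.

\bibitem{Thm} A.~Thomason. An extremal function for contractions of graphs. \emph{Math. Proc. Cambridge Philos. Soc.}, 95:261--265, 1984.

\bibitem{Tho} C.~Thomassen. Some remarks on Haj\'os' conjecture. \emph{J. Combin. Theory Ser. B}, 93:95--105, 2005.

\end{thebibliography}
\end{document}
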